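\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\im}{\operatorname{Im}}
\title{The mobility edge of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every large constant $d$ the adjacency operator of the local
limit of $G(n,d/n)$ has an Anderson transition, and we locate it with
exponential precision. There is a number $E_c=d+1+O(1/d)$ such that absolutely
continuous spectrum fills the interval $|E|<E_c-e^{-d/300}$, while for
$|E|>E_c+e^{-d/300}$ the spectrum is pure point, with exponentially decaying
eigenfunctions.
\end{abstract}

\section{Introduction}
Let $T$ be the Galton--Watson tree with root $o$ in which the number of children
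of a vertex is Poisson with mean $d>1$. This tree is the local limit of the
random graph $G(n,d/n)$. Its {\em adjacency operator} acts on finitely supported
functions by $(A\psi)(x)=\sum_{y\sim x}\psi(y)$. It is almost surely essentially
self-adjoint \cite{BLS}, and we keep the letter $A$ for its closure in
$\ell^2(T)$. We write $\mu_v$ for the spectral measure of $A$ at $\delta_v$. The
spectral measure of $G(n,d/n)$ at a random vertex converges in law to $\mu_o$
(see \cite{BL}). A point $E$ of the spectral axis is called an {\em energy}.

Absolutely continuous spectrum describes states that travel through the graph,
and pure point spectrum describes states that are trapped by its disorder. An
energy which separates the two is a {\em mobility edge}. For a regular tree with
an independent random potential, such an edge was predicted in \cite{ATA}.
Aizenman and Molchanov \cite{AM} proved localization at high energies. Aizenman
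and Warzel \cite{AW} discovered that rare resonances create extended states far
outside the spectrum of the tree itself. For large degrees Bapst \cite{Bap} found
the asymptotic position of the edge, and Aggarwal and Lopatto \cite{AL} proved
that it is sharp. These results need a potential with a density.

A mobility edge has long been predicted for sparse random graphs too \cite{FM,EE}
(see also the discussion in \cite{AL}). Here the only disorder is in the degrees,
which are discrete. One consequence is that $\Ex\mu_o$ has a dense set of atoms
\cite{Sal}. This measure also has a continuous part \cite{BSV}, and its behavior
at zero is described in \cite{CS}. The closest result to ours is due to Arras and
Bordenave \cite{AB}. They showed that for large $d$ the measure $\mu_o$ has
positive density on a set of energies of measure of order $\sqrt d$, and they
expected the upper part of the spectrum to be purely atomic. Alt, Ducatez and
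Knowles \cite{ADK} established a mobility edge when $d$ grows with $n$, within the
range $\sqrt{\log n}\ll d=O(\log n)$. For constant $d$, Hiesmayr and McKenzie
\cite{HM} localized the eigenvectors of $n^{o(1)}$ extreme eigenvalues. To our
knowledge, even the order of magnitude of the mobility edge of $T$ has not been
determined in the literature.

Our starting point is the theorem of Krivelevich and Sudakov \cite{KS} that the
largest eigenvalue of $G(n,p)$ is $(1+o(1))\max\{\sqrt\Delta,np\}$, where $\Delta$
is the maximum degree. Their idea is that vertices of high degree are rare and
can be cut out as stars, and that the remaining graph is governed by its average
degree. The same two terms compete in our problem. An energy $E\gg\sqrt d$ is
produced by stars with about $E^2$ leaves. Between the stars a wave loses a
factor of about $E$ at each step, while the number of paths gains a factor $d$.
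So the stars should stay isolated exactly when $E$ exceeds the average degree. We
confirm this in a precise form.

\begin{theo}\label{main}
For every sufficiently large $d$ there is a number $E_c=d+1+O(1/d)$ with the
following property. Put $h=e^{-d/300}$. Then almost surely, on the event that $T$
is infinite:

\noindent $(i)$\, The absolutely continuous part of $\mu_o$ has positive density
at almost every $E$ with $|E|<E_c-h$.

\noindent $(ii)$\, On $d^{3/4}<|E|<E_c-h$ the singular subspace of $A$ is spanned
by eigenfunctions of finite support.

\noindent $(iii)$\, On $|E|>E_c+h$ the spectrum of $A$ is pure point. Its spectral
subspace is spanned by eigenfunctions with
$\sum_x e^{\alpha|x|}|\psi(x)|<\infty$, where $|x|$ is the depth of $x$ and
$\alpha=\alpha(d)>0$.
\end{theo}

The number $E_c$ is defined in Section 2 by counting walks in a tree from which
the high degrees have been removed. We do not determine the spectral type when
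$|E|$ is within $h$ of $E_c$. In particular, we do not prove that the transition
happens at a single point. What follows at once is that extended states reach far
beyond the interval $[-2\sqrt d,2\sqrt d]$, which carries almost all of
$\Ex\mu_o$:

\begin{coro}
For large $d$, almost surely on the event that $T$ is infinite, the absolutely
continuous spectrum of $A$ is symmetric and has maximum $d+1+O(1/d)$.
\end{coro}

Besides the decomposition of \cite{KS}, we use the fractional moments of
\cite{AM}, the averaging argument of Simon and Wolff \cite{SW}, and the resonance
mechanism and quantile argument of \cite{AW}. All three need a density, and our
main task is to extract one from the branching. For this we accumulate variance
scale by scale, an idea familiar from self-similar measures \cite{KK}. Iterated
anticoncentration for Green functions appears in \cite{ADK}.

Section 2 contains the probabilistic estimates and the definition of $E_c$.
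Section 3 turns them into a proof of Theorem \ref{main}, and Section 4 discusses
what remains open.

We always assume that $d$ is large. Logarithms are natural, and
$\Ex[X;\mathcal A]$ means $\Ex[X\mathbf 1_{\mathcal A}]$. Since $T$ is bipartite,
$A$ and $-A$ are unitarily equivalent by a change of signs, so we consider only
$E\ge0$.

\section{Some properties of the Poisson tree}
Let $T_v$ be the subtree formed by $v$ and its descendants. Let $G(x,y;z)$ denote
the entries of $(z-A)^{-1}$, and let $\Gamma_v(z)$ be the root entry of the
resolvent of $T_v$. The Schur complement formula gives
\begin{equation}\label{rec}
\Gamma_v=\frac1{z-S_v},\qquad S_v=\sum_{w\text{ child of }v}\Gamma_w,\qquad
G(o,x)=\prod_{v\text{ on the path from }o\text{ to }x}\Gamma_v .
\end{equation}
The subtrees at the children of a vertex form a Poisson process, so children of
disjoint types can be treated independently. If we delete the edges of a path
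$o=x_0,\ldots,x_L=x$, the component $F_k$ of $x_k$ is called the {\em side tree}
of $x_k$. The Mecke formula \cite{LP} yields
\begin{equation}\label{mecke}
\Ex\sum_{|x|=L}f(F_0,\ldots,F_L)=d^L\,\Ex f(T_0,\ldots,T_L)
\end{equation}
for $f\ge0$, where the $T_k$ are independent copies of $T$.

Given $E$ and real numbers $V_k$, let $H[a,b]$ be the tridiagonal matrix with
diagonal entries $E-V_a,\ldots,E-V_b$ and neighboring entries $-1$. Put
$g[a,b]=1/\det H[a,b]$, and $g=1$ for an empty interval. If $V_k$ is the value of
$S$ at the root of $F_k$, then $G(o,x;E)=g[0,L]$. By Cramer's rule,
\begin{equation}\label{cramer}
g[i,L]=g[i,a-1]\cdot H[i,L]^{-1}(a,b)\cdot g[b+1,L]\qquad(i\le a\le b\le L).
\end{equation}
Suppose that all $|E-V_k|\ge10$, that $|u_0|\le2$, and that
$u_k=1/(E-V_k-u_{k-1})$ for $1\le k\le\ell$. Then $|u_k|\le1/8$ and
\begin{equation}\label{dist}
\tfrac12|g[1,\ell]|\le|u_1\cdots u_\ell|\le2|g[1,\ell]|.
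\end{equation}
Indeed, the product equals $g[1,\ell]$ when $u_0=0$. A different $u_0$ changes
$u_1$ by a factor in $[5/6,5/4]$, and the resulting error shrinks by a factor of
at least $64$ at each later step.

We need a notion of strong branching which does not depend on the energy. Set
$K=2^{18}$ and $\kappa=e^{-d/3}$. Every vertex is $0$-robust. A vertex is
$(k+1)$-robust if it and each of its children have at least $K$ children that are
$k$-robust. It is {\em robust} if it is $k$-robust for all $k$. It is
{\em fertile} if it has at least $K$ robust children, and {\em strong} if it has
at least $K+1$. Thus a vertex is robust exactly when it and all its children are
fertile. We apply these words to a tree when they apply to its root.

\begin{lemma}\label{types}
$(i)$\, The root is robust with probability at least $1/2$, and strong with
probability at least $1-\kappa$.

\noindent $(ii)$\, Let $\mathcal D$ consist of the vertices that are not strong,
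together with their neighbors. Almost surely all components of $\mathcal D$ are
finite.
\end{lemma}

\noindent{\bf Proof.}\, A Poisson variable of mean at least $d/2$ is at most $K$
with probability at most $\kappa$. So if $k$-robustness has probability at least
$1/2$, then $(k+1)$-robustness fails with probability at most $(d+1)\kappa<1/2$.
These events decrease with $k$, and (i) follows.

Call a side tree defective if its root, or a child of its root, is not strong in
it. This has probability at most $(d+1)\kappa$. An infinite component of
$\mathcal D$ contains a descending ray, and among any three consecutive vertices
of the ray one has a defective side tree. By (\ref{mecke}), the expected number of
such paths with $3m$ edges from the root is at most $(3d^3(d+1)\kappa)^m\to0$. The
same holds in every $T_v$. $\quad\Box$

\bigskip
The next lemma is our source of smoothness. A random variable $X$ is
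{\em $(\delta,v)$-spread} if there is an exchangeable pair $(X,X')$ with
$|X-X'|\le\delta$ and $\Ex(X-X')^2\ge v\delta^2$. Exchangeability and the marginal
law survive if we reset $X'=X$ on an event which is symmetric in $X,X'$, or
independent of them. We call this {\em discarding} the event.

\begin{lemma}\label{fourier}
Let $R\ge K$, $0<v_0\le R^{-7}$ and $0\le p\le v_0/(256K)$. For $1\le m\le n$ let
$Y_m$ have the law of $1/(Z_m-Y^{(1)}-\cdots-Y^{(K)})$, where the $Y^{(i)}$ are
copies of $Y_{m-1}$ and all $K+1$ variables are independent. Assume that:

\noindent $(a)$\, $\Pb(|Y_m|>2/R)\le p$ and $\Pb(|Z_m|\notin[R,2R])\le p$ for all $m$;

\noindent $(b)$\, every $Y_m$ is $(\delta,v_0)$-spread for $16/R\le\delta\le R$;

\noindent $(c)$\, either all the $Y_m$ have the same law, or $1/Y_0$ is uniform on
a subinterval of $[R,2R]$ of length one.

\noindent Then for $4\le r\le n$ and $|\xi|\ge R^{2r+3\log(1/v_0)+3}$,
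$$|\Ex e^{i\xi Y_n}|\le e^{-2^r}+3K^rp+R^{6r}/|\xi|.$$
\end{lemma}

\noindent{\bf Proof.}\, Suppose that $Y_{m-1}$ is $(\delta,v)$-spread with
$v\ge v_0$, and put $w=\min(Kv,1)$. After discarding an independent event, its
pair has mean square difference exactly $w\delta^2/K$. Take $K$ independent such
pairs and let $D$ be the sum of their differences. The summands are symmetric, so
$\Ex D^2=w\delta^2$ and $\Ex D^4\le4w\delta^4$. Hence
$\Ex[D^2;|D|\le4\delta]\ge3w\delta^2/4$, and $X=Z_m-\sum Y^{(i)}$ is
$(4\delta,w/32)$-spread. Discard the event that $|X|$ or $|X'|$ lies outside
$[R/2,3R]$. Its probability is at most $2(K+1)p\le w/64$. On the remaining event,
inversion multiplies the difference by a factor between $1/(9R^2)$ and $4/R^2$.
Since $64\cdot36^2<2^{17}$, the variable $Y_m$ is
$(16\delta/R^2,\min(2v,2^{-17}))$-spread.

We claim that every $Y_m$ is $(\delta,\min(2^jv_0,2^{-17}))$-spread whenever
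$\delta=\delta_0(16/R^2)^j$ with $16/R<\delta_0\le R$. For $j=0$ this is (b). The
previous paragraph gives the induction step for $m\ge1$, and also for $m=0$ if all
the laws coincide. It remains to treat $Y_0$ in the second case of (c). For
$\delta\le1$, cut a unit interval into $\lfloor1/\delta\rfloor$ equal pieces and
swap the two halves of each piece. This shows that $1/Y_0$ is
$(\delta,1/4)$-spread. So $Y_0$ is $(\delta,1/64)$-spread for $\delta\le R^{-2}$,
which covers $j\ge2$. It is also $(\delta,R^{-6}/64)$-spread for
$R^{-2}\le\delta\le R$, which covers $j\le1$. The claim follows. In particular,
every $Y_m$ is $(\delta,2^{-17})$-spread for $\delta\le R^{-3\log(1/v_0)-3}$.

Now unfold $r$ steps of the recursion. This writes $Y_n=F(y_1,\ldots,y_N)$, where
$N=K^r$, the $y_i$ are independent copies of $Y_{n-r}$, and $F$ depends on fewer
than $N$ copies of the variables $Z_m$. Put $\delta=(R/2)^{2r}/|\xi|$, and extend
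the $y_i$ to independent pairs $(y_i,y_i')$ showing that they are
$(\delta,2^{-17})$-spread. Outside an event of probability $3Np$, all the $Z$'s have
modulus in $[R,2R]$ and all $y_i,y_i'$ have modulus at most $2/R$. In that case,
on the cube $[-2/R,2/R]^N$, every intermediate value of the recursion has modulus
in $[1/(3R),2/R]$. The derivative $\partial_iF$ is the product of the squares of
$r$ such values. Therefore
$$(3R)^{-2r}\le\partial_iF\le(2/R)^{2r},\qquad
|\partial_i\partial_jF|\le2r(2/R)^{2r+1}\le1 .$$
Condition on the $Z$'s and on the unordered pairs $\{y_i,y_i'\}$. Each $y_i$ is
then the midpoint of its pair plus an independent random sign times
$|y_i-y_i'|/2$. Replacing $F$ by its linear approximation at the midpoints changes
$\xi F$ by at most $|\xi|N^2\delta^2\le R^{6r}/|\xi|$. After this replacement the
conditional expectation of $e^{i\xi F}$ has modulus $\prod\cos a_i$, where
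$36^{-r}|y_i-y_i'|/(2\delta)\le a_i\le1/2$. Finally, $\cos a\le e^{-a^2/2}$ for
these $a$, and
$$\prod_{i=1}^N\Ex\exp\Big(-\frac{(y_i-y_i')^2}{8\cdot36^{2r}\delta^2}\Big)
\le\exp\big(-2^{-21}K^r36^{-2r}\big)\le e^{-2^r}.\quad\Box$$

\bigskip
To work at real energies we truncate the tree. Let $T^{(n)}$ be the ball of radius
$n$ around $o$, with independent potentials (diagonal entries), uniform on $[0,1]$,
at the vertices of depth $n$. At such a vertex $S_v$ is the potential, and above it
(\ref{rec}) holds. Write $S^{(n)}$ for the resulting $S_o$. The words robust and
fertile still refer to the whole tree $T$. If $E$ is transcendental, then almost
surely it is not an eigenvalue of any subforest of $T^{(n)}$, so all the quantities
we use are well defined.

A vertex is {\em calm} if $|S_v|\le\sqrt E$, and {\em wild} otherwise. For large
$E$, a calm vertex has $1/(2E)\le\Gamma_v\le2/E$. Put
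$$\beta=e^{-E/2},\qquad\rho=\exp(\log^3E).$$
We show that wild vertices are rare by tracing them back to large stars.

\begin{lemma}\label{reg}
Let $E\ge d^{3/4}$ be transcendental. Then for every $n\ge0$:

\noindent $(i)$\, $\Pb(|S^{(n)}|>\sqrt E)\le\beta$.

\noindent $(ii)$\, The measure $\Pb(S^{(n)}\in\cdot\,,\ o\text{ is fertile})$ has a
density bounded by $\rho$.
\end{lemma}

\noindent{\bf Proof.}\, Both parts are clear for $n=0$. We assume both for all
depths less than $n$.

(i)\, Call a vertex simple if it has at most $E^{3/2}/4$ children and at most one
of them is wild. The calm children of a simple vertex contribute an amount in
$[0,\sqrt E/2]$ to its value of $S$. Since $d\le E^{4/3}$, a vertex of depth less
than $n$ fails to be simple with probability at most
$e^{-E}+(d\beta)^2\le2d^2e^{-E}$.

Suppose that the root is wild. A simple wild vertex has exactly one wild child.
We follow these children along a path $o=x_0,x_1,\ldots$ until we meet a vertex
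$x_J$ which is not simple. Here $J<n$, since vertices of depth $n$ are calm. For
$k<J$ let $V_k\in[0,\sqrt E/2]$ be the value of $S$ in the side tree of $x_k$.
The numbers $u_k=E-S_{x_k}$ satisfy
\begin{equation}\label{back}
u_{k+1}=\frac1{E-V_k-u_k}.
\end{equation}
If $J\ge1$, then $|V_0+1/u_1|>\sqrt E$, so $|u_1|\le1$. The maps in (\ref{back})
send $[-1,1]$ into itself and have derivative at most $4/E^2$ there. Thus for
$k\ge1$ the number $u_k$ lies in an interval of length at most $2(4/E^2)^{k-1}$
determined by $V_1,\ldots,V_{k-1}$.

Apply (\ref{mecke}), and let $k$ be the last index in $[1,J-1]$ whose side tree is
fertile, if there is one. We have $u_k=E-V_k-\Gamma_{x_{k+1}}$, and $V_k$ is
independent of $\Gamma_{x_{k+1}}$ and of the interval. So we may use (ii) for
$V_k$. Summing over $J$ and $k$, we bound the probability that the root is wild by
$$2d^2e^{-E}\Big(1+\sum_{J\ge1}d^J\Big(\kappa^{J-1}+
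\sum_{k=1}^{J-1}2\rho\,(4/E^2)^{k-1}\kappa^{J-1-k}\Big)\Big)
\le2d^2e^{-E}(1+2d+8\rho d^2)\le\beta .$$

(ii)\, For $m<n$ let $X_m$ have the law of $S^{(m)}$ given that $o$ is robust, and
put $Y_m=1/(E-X_m)$. Given that the root is fertile, or given that it is robust,
the subtrees at its first $K$ robust children are independent robust trees, and
they are independent of the other children. So under either conditioning
$S^{(m+1)}$ is a sum of $K$ independent copies of $Y_m$ and of an independent
remainder.

Let $\rho_m$ be the best density bound in (ii) over all depths up to $m$, so that
$\rho_0\le1$. We first check that
\begin{equation}\label{loss}
\text{the density of $Y_m$ is at most }16E^4\rho_m .
\end{equation}
This is clear for $m=0$. For $m\ge1$, the density $f$ of $X_m$ is at most
$2\rho_m$. All children of a robust root are fertile, and on the fertile event the
value $\Gamma$ of a child has density at most $\rho_m/\gamma^2$ at $\gamma$. If $k$
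numbers add up to $x$, one of them has modulus at least $|x|/k$. So the $k$-fold
convolution has density at most $k^3\rho_m/x^2$ at $x$. Averaging over the Poisson
number $k$ gives $f(x)\le4d^3\rho_m/x^2$. The density of $Y_m$ at $1/(E-x)$ is
$(E-x)^2f(x)$, and (\ref{loss}) follows by considering $|x|\le E$ and $|x|>E$.

Put $r=\lceil\log E\rceil$. If $n\le r$, then iterating (\ref{loss}) gives
$\rho_n\le(16E^4)^r\le\rho$. For $n>r$ we apply Lemma \ref{fourier} to
$Y_0,\ldots,Y_{n-1}$, with $R=2E/3$, $v_0=E^{-10}$ and $p=2(K+1)\beta$. Condition
(c) is clear. Condition (a) follows from (i), because $Z_m\in[R,2R]$ if the root
and its first $K$ robust children are calm.

For (b) with $m=0$, take an independent pair. For $m\ge1$, note that the number of
robust children of a robust root takes each of two consecutive values near its
mean with probability at least $1/d$. Hence there is an exchangeable pair
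$(X_m,X_m')$ whose members differ by a copy of $Y_{m-1}$ with probability $2/d$,
and are equal otherwise. Discard everything except the event that
$|X_m|,|X_m'|\le\sqrt E$ and $1/(2E)\le|X_m-X_m'|\le2/E$. This event has
probability at least $1/d$, and on it $1/(8E^3)\le|Y_m-Y_m'|\le8/E^3$. This gives
(b).

The lemma shows that $\varphi(\xi)=\Ex e^{i\xi Y_{n-1}}$ has modulus at most $3/E$
for $|\xi|\ge\xi_0=E^{40\log E}$. By Fourier inversion, Plancherel's identity and
(\ref{loss}), the density in (ii) is at most
$$\frac1{2\pi}\int|\varphi|^K\le\frac{\xi_0}{\pi}+(3/E)^{K-2}\cdot16E^4\rho\le\rho.
\quad\Box$$

\bigskip
Next we remove the high degrees. Let $T^\circ$ be obtained from $T$ by keeping only
the first $\lfloor2d\rfloor$ children of each vertex. For $E\ge d/2$ its Green
function is a convergent sum over walks, a walk with $j$ steps having weight
$E^{-j-1}$. We have $1/E\le\Gamma^\circ_v\le2/E$, and the value $S^\circ(E)$ at the
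root lies in $[0,8]$ and is non-increasing in $E$. Let $g^\circ_E[1,k]$ denote
$g[1,k]$ when the $V_i$ are independent copies of $S^\circ(E)$. It is the sum over
walks between the ends of a path on $k$ vertices which carries a copy of $T^\circ$
at each vertex. Concatenation of walks shows that $\Ex g^\circ_E[1,k]$ is
supermultiplicative in $k$. We may therefore define
$$\lambda(E)=\lim_k\big(\Ex g^\circ_E[1,k]\big)^{1/k}
=\sup_k\big(\Ex g^\circ_E[1,k]\big)^{1/k},\qquad
E_c=\inf\{E\ge d/2:\ d\lambda(E)\le1\}.$$
Put $\varepsilon=e^{-d/200}$ and $\ell_0=\lceil d/(100\log d)\rceil$.

\begin{lemma}\label{prune}
$(i)$\, $E_c=d+1+O(1/d)$. Moreover $d\lambda(E)\le1-4h^2$ for $E\ge E_c+h/2$, and
$d\lambda(E)\ge1+4h^2$ for $d/2\le E\le E_c-h/2$.

\noindent $(ii)$\, Let $d/2\le E\le2d$. Suppose that real random numbers
$S_v,\Gamma_v$ satisfy the recursion (\ref{rec}) down to depth $\ell_0$, and that
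the expected number of wild vertices at each depth $k\le\ell_0$ is at most
$d^k\beta$. Then with probability at least $1-e^{-d/5}$ the root and its children
are calm and $|S_o-S^\circ(E)|\le\varepsilon$.
\end{lemma}

\noindent{\bf Proof.}\, (i)\, Each walk counted in $g^\circ_E[1,k]$ has at least
$k-1$ steps. So $E\lambda(E)$ is non-increasing. Writing $g^\circ_E$ as a product
as in (\ref{dist}) gives
$$\Ex\frac1{E-S^\circ}\le\lambda(E)\le\Ex\frac1{E-S^\circ-2/E}.$$
For $d\le E\le d+2$ we have $\Gamma^\circ_v=1/E+O(1/E^2)$, hence
$\Ex S^\circ=1+O(1/d)$ and $1/\lambda(E)=E-1+O(1/d)$. This locates $E_c$. The two
inequalities follow by comparing $E\lambda(E)$ with its values at $E_c\pm h/4$.

(ii)\, The expected number of vertices of depth at most $\ell_0$ which are wild or
have more than $2d$ children is at most
$2d^{\ell_0}(e^{-d/4}+e^{-d/3})\le e^{-d/5}$. Suppose that there are none. Then
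$|S_v-S_v^\circ|\le2\sqrt E$ at depth $\ell_0$. Since
$\Gamma_v-\Gamma_v^\circ=\Gamma_v\Gamma_v^\circ(S_v-S_v^\circ)$, the largest error
is multiplied by at most $2d(2/E)^2\le32/d$ when we go up one level. Finally
$2\sqrt E(32/d)^{\ell_0}\le\varepsilon$. $\quad\Box$

\bigskip
The last lemma of this section splits a path into short pieces around the
exceptional vertices, and stretches which behave as in $T^\circ$. Attach to the
root of $T^{(n)}$ a parent $o^-$ with an independent potential, uniform on
$[-1,0]$. Let $G_n^+$ be the Green function of this tree. Put $s=1-h^3$ and
$t=(1+h^2)d$.

\begin{lemma}\label{chain}
For every compact interval $I\subset(E_c+h,\infty)$ there is $C=C(d,I)$ such that,
for all $n$ and all $L<n-\ell_0$,
$$\Ex\int_I\sum_{|x|=L}|G_n^+(o^-,x;E)|^s\,dE\le C(1+h^2)^{-L}.$$
\end{lemma}

\noindent{\bf Proof.}\, Number the vertices of the path from $o^-$ to $x$ by
$0,\ldots,L+1$ and call them sites. By (\ref{mecke}) we may take their side trees
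to be independent, at the cost of a factor $d^L$. A site is fertile if its side
tree is. Fix a transcendental $E\in I$. A site $k$ is {\em quiet} if
$-\sqrt E\le V_k\le S^\circ(F_k)+\varepsilon$ in the case $E\le2d$, and if
$|V_k|\le\sqrt E$ in the case $E>2d$. It is {\em good} if it is fertile and quiet.
Site $0$, where $V_0$ is the potential, is declared good. By Lemmas \ref{reg} and
\ref{prune}, a site fails to be quiet with probability at most $\beta'=e^{-E/10}$.
It fails to be good with probability at most $\kappa'=2e^{-d/10}$.

We need two estimates. The first is that, for an interval of $k$ sites,
\begin{equation}\label{quiet}
\Ex[|g|^s;\text{ all $k$ sites are quiet}]\le\big((1-4h^2)/d\big)^{sk}
\le\big((1-h^2)/t\big)^k .
\end{equation}
For $E>2d$ this holds because $|g|\le(E-\sqrt E-1)^{-k}$. For $E\le2d$, on quiet
sites $g$ is positive and increasing in each $V_k$, so
$g\le g^\circ_{E-\varepsilon}$. (For site $0$ use any independent copy of
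$S^\circ$.) Now apply Jensen's inequality and Lemma \ref{prune}(i).

The second is the a priori bound of \cite{AM}. Let $\gamma$ be the $(a,b)$ entry
of the inverse of some $H[i,M]$. Conditionally on all sites other than $a$ and
$b$,
\begin{equation}\label{apriori}
\Ex[|\gamma|^s;\ a,b\text{ are fertile}]\le Q:=6\rho/(1-s).
\end{equation}
It suffices to bound the probability that $a,b$ are fertile and $|\gamma|>\tau$ by
$6\rho/\tau$. For $a=b$ this is immediate from Lemma \ref{reg}(ii). For $a<b$ the
Schur complement formula gives $\gamma=\omega/(uu'-\omega^2)$, where $\omega$ is
fixed and $u,u'$ are translates of $-V_a,-V_b$. Suppose that $|\gamma|>\tau$. If
$|u'|\ge|\omega|$, then $|u-\omega^2/u'|<1/\tau$. The case $|u|\ge|\omega|$ is
symmetric. If both are smaller than $|\omega|$, then $0<|\omega|-|u|<1/\tau$. Each
of the three cases has probability at most $2\rho/\tau$.

Fix a site $M$, and add an arbitrary constant to $V_M$. For $i<M$ let
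$$B_i=t^{M-i}\,\Ex[|g[i,M]|^s;\ i\text{ is good},\ M\text{ is fertile}].$$
We show by downward induction that $B_i\le B:=8tQh^{-2}$. Let $w$ be the first site
in $(i,M)$ which is not quiet, and put $w=M$ if there is none. Let $a$ be the last
fertile site in $[i,w)$. Let $b$ be the first site in $(w,M-2]$ such that $b$ and
$b+1$ are both good, and put $b=M$ if there is none.

Fix the values of $a,w,b$, factor $g[i,M]$ by (\ref{cramer}), and integrate over
the sites $a,b$ first, using (\ref{apriori}). What remains involves disjoint sets
of sites:
\begin{itemize}
\item The $k=a-i$ sites of $[i,a-1]$ are quiet, and (\ref{quiet}) applies.
\item The $l$ sites of $(a,w)$ are not fertile, which has probability at most
$\kappa^l$.
\item If $w<M$, then $w$ is not quiet, and no two consecutive sites among the $m$
sites of $(w,b)$ are good. This has probability at most
$\beta'(2\kappa')^{\lfloor m/2\rfloor}$.
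\item If $b<M$, the interval $[b+1,M]$ contributes at most $Bt^{-(M-b-1)}$.
\end{itemize}
Now $\sum_k(1-h^2)^k=h^{-2}$, $\sum_l(t\kappa)^l\le2$ and
$\sum_mt^m(2\kappa')^{\lfloor m/2\rfloor}\le4t$. The length $M-i$ equals $k+l+1$ if
$w=M$. It equals $k+l+m+2$ if $w<b=M$, and $k+l+m+3+(M-b-1)$ if $b<M$. Therefore
$$B_i\le2h^{-2}Q\big(t+4t\beta'(t^2+t^3B)\big)\le B,$$
because $8t^4h^{-2}Q\beta'=48t^4h^{-5}\rho\,e^{-E/10}\le1/4$ for $E\ge d$.
Together with (\ref{apriori}) for $M=0$, this proves
$\Ex[|g[0,M]|^s;M\text{ is fertile}]\le Bt^{-M}$ for every $M$ and every shift of
$V_M$.

Finally let $M$ be the last fertile site of the whole path. Then $g[0,L+1]$ is the
product of $g[M+1,L+1]$ and of $g[0,M]$ with $V_M$ shifted by an amount which
depends only on the later sites. Given the later sites, the second factor
contributes at most $Ct^{-M}$, uniformly for almost all $E\in I$. The first factor
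is $1$, or an entry of the resolvent of a finite symmetric matrix. By Boole's
inequality, its modulus exceeds $\tau$ on a set of energies of measure $O(1/\tau)$.
So the integral of its $s$th power over $I$ is bounded by a constant. The event
that the later sites are not fertile does not depend on $E$, and has probability
at most $\kappa^{L+1-M}$. The required expectation is thus at most
$Cd^L\sum_Mt^{-M}\kappa^{L+1-M}\le C'(d/t)^L$. $\quad\Box$

\section{The proof of the main theorem}
We first collect some general facts. Write $P_I$ for the spectral projection of $A$
on a set $I$, and let $\eta$ tend to zero from above.

\begin{prop}\label{facts}
The following hold almost surely.

\noindent $(i)$\, For almost every $E$ the limits $\Gamma_v(E+i0)$ exist and are
finite and non-zero. The absolutely continuous part of $\mu_o$ has density
$-\im\Gamma_o(E+i0)/\pi$. The singular part is carried by the set where
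$\im\Gamma_o(E+i\eta)\to-\infty$. For every $E$,
$i\eta G(\cdot,o;E+i\eta)\to P_{\{E\}}\delta_o$.

\noindent $(ii)$\, If $E$ is not an eigenvalue and $\psi\in\ell^2(T)$ solves
$(E-A)\psi=\delta_o$ pointwise, then $G(\cdot,o;E+i\eta)\to\psi$ in $\ell^2$, and
$\Gamma_o(E+i\eta)=\psi(o)-i\eta\|\psi\|^2+o(\eta)$.

\noindent $(iii)$\, The root spectral measures of $T^{(n)}$ converge weakly to
$\mu_o$. If $S_o(E+i0)$ is real for almost all $E$ in a bounded set $B$, then
$S^{(n)}(E)\to S_o(E+i0)$ in measure on $B$.

\noindent $(iv)$\, A property of rooted trees which holds almost surely for $(T,o)$
holds for $(T,v)$, for all $v\in T$.
\end{prop}

\noindent{\bf Proof.}\, Part (i) is standard \cite{AWbook}. Part (iv) holds because
$T$ is unimodular \cite{AldL}. In (ii), essential self-adjointness puts $\psi$ in
the domain of $A$. The claims then follow from the spectral theorem and the
identities $G(\cdot,o;z)=\psi-i\eta(z-A)^{-1}\psi$ and
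$\Gamma_o(z)=\psi(o)-i\eta\langle\psi,G(\cdot,o;z)\rangle$, where $z=E+i\eta$.

For (iii), the truncated operators eventually agree with $A$ on every finitely
supported function, so they converge to $A$ in the strong resolvent sense. The
functions $f_n=(S^{(n)}+i)/(S^{(n)}-i)$ are analytic and bounded by $1$ in the upper
half-plane, and converge there to $f=(S_o+i)/(S_o-i)$. Hence their boundary values
converge weak-$*$ in $L^\infty(\mathbb R)$. Since $|f|=1$ on $B$, we get
$\int_B|f_n-f|^2\le2\int_B(1-\operatorname{Re}f_n\bar f)\to0$. $\quad\Box$

\bigskip
The next lemma lets us ignore exceptional sets of energies. Part (i) is a form of
the averaging in \cite{SW}.

\begin{lemma}\label{avg}
Let $I\subset(d^{3/4},\infty)$ be a compact interval.

\noindent $(i)$\, Let $\mathcal N(T)\subset I$ depend measurably on $T$ and have
Lebesgue measure zero almost surely. Then almost surely, if $o$ is strong,
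$\mu_o(\mathcal N(T_y))=0$ for every child $y$ of $o$.

\noindent $(ii)$\, Almost surely the following holds. If a closed invariant subspace
$\mathcal H$ of the range of $P_I$ contains $P_I\delta_v$ for every strong $v$, then
its orthogonal complement in that range lies in the closed span of the finitely
supported eigenfunctions.
\end{lemma}

\noindent{\bf Proof.}\, (i)\, Deleting one child of a strong root leaves a fertile
tree. By (\ref{mecke}) it is therefore enough to consider two independent trees
$F,T'$, with $T'$ attached below the root of $F$. We show that
$\Ex[\mu_o;F\text{ is fertile}\mid T']$ is absolutely continuous near $I$.

In the truncated tree, $1/\Gamma_o(E)=\Phi(E)=E-S_F(E)-\Gamma_{T'}(E)$. The root
spectral measure has an atom of mass $1/\Phi'(E)$ at each zero $E$ of $\Phi$. So
the mass of an open interval $J$ is at most
$$\liminf_{\delta\to0}\frac1{2\delta}\int_J\mathbf 1\{|\Phi(E)|<\delta\}\,dE .$$
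By Fatou's lemma and Lemma \ref{reg}(ii), applied to $S_F$, the conditional
expectation of this mass on the fertile event is at most $|J|\sup_J\rho$. Since $J$
is open, the bound passes to the weak limit $n\to\infty$.

(ii)\, Let $\mathcal K$ be the complement. It is invariant under $A$, and its
members vanish at all strong vertices. So each $f\in\mathcal K$ is the sum of its
restrictions $f\mathbf 1_C$ to the components $C$ of the set $\mathcal D$ in Lemma
\ref{types}. Moreover $A(f\mathbf 1_C)=(Af)\mathbf 1_C$. For a fixed $C$ these
restrictions form a finite-dimensional invariant space of finitely supported
functions, and such a space is spanned by eigenfunctions. $\quad\Box$

\bigskip
Call an energy $E$ {\em frozen} if $\Gamma_o(E+i0)$ almost surely exists and is a
non-zero real number. At a frozen energy we write $\Gamma_v,S_v,G(o,x)$ for the
boundary values, which satisfy (\ref{rec}). For $z=E+i\eta$ put
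$\Theta_v=-\im\Gamma_v(z)>0$. Then
\begin{equation}\label{theta}
\Theta_v=|\Gamma_v(z)|^2\Big(\eta+\sum_{w\text{ child of }v}\Theta_w\Big).
\end{equation}
For $0<p<1$ let $y_p=y_p(\eta)>0$ be a quantile, so that
$\Pb(\Theta_o>y_p)\le p\le\Pb(\Theta_o\ge y_p)$. The following lemma is an analogue
of the resonance criterion of \cite{AW}.

\begin{lemma}\label{res}
Let $E$ be frozen, and suppose that the law $\nu$ of $\Gamma_o$ has a non-zero
absolutely continuous part. Let $m\ge1$ be an integer and $R_0<\infty$. Let
$\mathcal W$ be a set of trees, in each of which $10\le|E-S_o|\le R_0$ and fewer
than $m$ children of the root have $|\Gamma|\ge1$. If $V_1,V_2,\ldots$ are the
values of $S_o$ in independent copies of $T$, then
$$\limsup_{\ell\to\infty}\Big(\Ex\big[|g[1,\ell]|;\text{ all $\ell$ trees are in }
\mathcal W\big]\Big)^{1/\ell}\le\frac md .$$
\end{lemma}

\noindent{\bf Proof.}\, Let $\Sigma$ be the set of points near which some convolution
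power $\nu^{*k}$ dominates a positive multiple of Lebesgue measure. It is open and
closed under addition. It is non-empty, since the convolution of two bounded
densities is continuous. So it contains a half-line. The law of $S_o$ is a mixture
of all the $\nu^{*k}$, and $\Gamma_o=1/(E-S_o)$. Hence $\Sigma$ also contains small
numbers of the sign opposite to that half-line. Therefore $\Sigma=\mathbb R$.

It follows that for every $p>0$ there is $c=c(p,E,d)>0$ such that
\begin{equation}\label{lower}
\Pb(E-S_o\in J\text{ and }T_y\in\Omega\text{ for some child }y)\ge c|J|
\end{equation}
for all intervals $J\subset[-1,1]$ and all sets of trees $\Omega$ of probability at
least $p$. To see this, choose $C$ with $\Pb(|\Gamma_o|>C)\le p/2$, and require that
the first child lie in $\Omega$ and have $|\Gamma|\le C$. Jointly with the event that
there is a first child, the sum over the other children has the distribution
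$\sum_k\Pb(\deg o=k+1)\nu^{*k}$. By compactness, this measure dominates a positive
multiple of Lebesgue measure on any bounded interval.

Suppose now that the conclusion fails. On $\mathcal W^\ell$ the values of
$|g[1,\ell]|$ fall into $O(\ell)$ dyadic ranges. So we can fix $\ell$, a number
$a\in(0,1)$ and a set $\mathcal B\subset\mathcal W^\ell$ such that
$$a\le|g[1,\ell]|\le2a\ \text{ on }\mathcal B,\qquad
M:=d^\ell\,\Pb(\mathcal B)\ge100\,m^\ell/a .$$
Let $n_\ell$ be the size of generation $\ell$, and put
$c_0=\min(1/2,M/\Ex n_\ell^2)$. Let $\Omega$ be any set of trees of probability at
least $c_0/2$. Denote by $\mathcal E(k,\tau)$ the event that $|\Gamma_o|\le1$ and
that some vertex $x$ of depth $k$ has $|G(o,x)|\ge\tau$ and has a child whose
subtree is in $\Omega$.

We first create a resonance. Consider a path $o=x_0,\ldots,x_{j\ell}=x$ whose first
$j\ell$ side trees form $j$ consecutive blocks from $\mathcal B$. The numbers
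$u_k=E-S_{x_k}$ satisfy (\ref{back}). If $u_0\in[1,2]$, then (\ref{dist}) gives
$$(a/2)^j\le|u_1\cdots u_{j\ell}|\le(4a)^j,\qquad\text{so}\qquad
|G(o,x)|\ge\tau_j:=\tfrac12(4a)^{-j}.$$
The derivative of $u_{j\ell}$ with respect to $u_0$ is $(u_1\cdots u_{j\ell})^2$.
So $u_0\in[1,2]$ means that $E-S_x$ lies in an interval $J\subset[-1,1]$ of length
at least $(a/2)^{2j}$, determined by the side trees. By (\ref{mecke}) and
(\ref{lower}), the expected number of these paths with $u_0\in[1,2]$ and with a
child of $x$ in $\Omega$ is at least $cM^j(a/2)^{2j}$. Each step of such a path goes
to a child with $|\Gamma|\ge1$, and its starting vertex has at most $m$ such
children. So there are never more than $m^{j\ell}$ such paths, and
$$\Pb(\mathcal E(j\ell,\tau_j))\ge p_j:=c\Big(\frac{Ma^2}{4m^\ell}\Big)^j,\qquad
\tau_jp_j\ge\frac c2\Big(\frac{100}{16}\Big)^j .$$
Fix $j$ so that $\tau_jp_j\ge4$.

Next we make the resonance likely. Suppose that $\mathcal E(k,\tau)$ has probability
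$p\le c_0$. Count the vertices $y$ of depth $\ell$ for which
$T_y\in\mathcal E(k,\tau)$ and the $\ell$ side trees above $y$ form a block from
$\mathcal B$. The expected count is $Mp$, and the expected number of pairs is at most
$p^2\Ex n_\ell^2/2\le Mp/2$. One such vertex implies $\mathcal E(k+\ell,\tau a/2)$, by
(\ref{dist}) applied to the reversed block. Hence
$\Pb(\mathcal E(k+\ell,\tau a/2))\ge Mp/2$.

Start from $\mathcal E(j\ell,\tau_j)$ and repeat this step until the probability
exceeds $c_0$. The number $i$ of steps satisfies $(M/2)^ip_j\le1$. As $a/2\ge2/M$, the
final threshold is $\tau_j(a/2)^i\ge\tau_jp_j\ge4$. Thus there is $k_0$, independent
of $\Omega$, such that $\Pb(\mathcal E(k,4))>c_0$ for some $k\le k_0$.

Finally take $\Omega=\{\Theta_o\ge y_{c_0/2}(\eta)\}$. As $\eta\to0$, with probability
tending to one we have $|G(o,x;E+i\eta)|\ge|G(o,x)|/2$ for all $|x|\le k_0$. By
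(\ref{theta}), $\Theta_o\ge|G(o,x;E+i\eta)|^2\Theta_w$ for any child $w$ of $x$. So for
small $\eta$ we have $\Theta_o\ge4y_{c_0/2}$ with probability greater than $c_0/2$.
This contradicts the definition of the quantile. $\quad\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{main}.}\, We begin with the high energies, that
is, with part (iii). Fix a compact interval $I\subset(E_c+h,\infty)$ and put
$\alpha=\frac12\log(1+h^2)$. Say that $\psi$ decays if
$\sum_xe^{\alpha|x|}|\psi(x)|<\infty$. Call $E$ {\em regular} for $T$ if it is not an
eigenvalue and $(E-A)\psi=\delta_o$ has a decaying solution.

By Lemma \ref{chain} and Fatou's lemma, almost surely, for almost every $E\in I$,
$$\liminf_{n\to\infty}\sum_{x\in T,\ |x|<n-\ell_0}e^{\alpha|x|}|G_n^+(o^-,x;E)|^s<\infty .$$
So along a subsequence $G_n^+(o^-,\cdot\,;E)$ converges pointwise on $T$ to a decaying
function $\psi$. If $U$ is the potential at $o^-$, the equations for the Green
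function become $(E-A)\psi=c\,\delta_o$ and $(E-U)c=1+\psi(o)$ for some number $c$. If
$c=0$, then $\psi\ne0$ and $E$ is one of countably many eigenvalues. Hence almost
every $E\in I$ is regular.

Suppose that $o$ is strong. By Lemma \ref{avg}(i), $\mu_o$-almost every $E\in I$ is
regular for all the trees $T_y$ at the children $y$ of $o$. Let $\psi_y$ be the
corresponding solutions. By Proposition \ref{facts}(ii),
$$\frac1{\Gamma_o(E+i\eta)}=E-\sum_y\psi_y(y)+i\eta\Big(1+\sum_y\|\psi_y\|^2\Big)+o(\eta).$$
If $E\ne\sum_y\psi_y(y)$, then $\Gamma_o$ has a finite real limit. By Proposition
\ref{facts}(i) these energies carry no $\mu_o$-mass. Otherwise $E$ is an atom of
$\mu_o$. Since $G(\cdot,o)$ equals $\Gamma_o$ times the root column of the resolvent of
$T_y$ on $T_y$, the vector $P_{\{E\}}\delta_o$ is then a multiple of
$\delta_o+\sum_y\psi_y$. Thus $P_I\delta_o$ lies in the closed span $\mathcal H$ of the
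decaying eigenfunctions with eigenvalues in $I$.

A strong vertex remains strong when it is made the root. So by Proposition
\ref{facts}(iv), $\mathcal H$ contains $P_I\delta_v$ for all strong $v$. Finitely
supported eigenfunctions decay, so Lemma \ref{avg}(ii) shows that $\mathcal H$ is the
whole range of $P_I$. Countably many intervals $I$ cover $(E_c+h,\infty)$, and (iii)
follows.

\medskip
We turn to part (i). For almost every $E$, (\ref{rec}) shows that $\Gamma_o(E+i0)$ is
real exactly when $\Gamma_y(E+i0)$ is real for all children $y$. The probability $q$
of this event therefore solves $q=e^{-d(1-q)}$. So either $E$ is frozen, or $q$ is the
extinction probability. In the second case $\im\Gamma_o(E+i0)\ne0$ almost surely on
infinite trees, because finite trees give real values. By Fubini's theorem it is
enough to prove that the frozen energies in $[0,E_c-h)$ have measure zero. We
consider two ranges.

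First let $B$ be the set of frozen energies in $[d^{3/4},E_c-h)$. By Proposition
\ref{facts}(iii) there is a subsequence along which $S^{(n)}(E)\to S_o$ in probability,
for almost every $E\in B$. At such a transcendental $E$, both parts of Lemma \ref{reg}
hold for $S_o$. In particular $\nu$ has a non-zero absolutely continuous part. We
obtain a contradiction from Lemma \ref{res} with $m=1$.

If $E\le d/2$, let $\mathcal W$ be the set of trees whose root and its children are
calm. Then $\Pb(\mathcal W)\ge0.9$, and $|g[1,\ell]|\ge(E+\sqrt E+1)^{-\ell}$ on
$\mathcal W^\ell$. This is impossible, as $0.9/(E+\sqrt E+1)>1/d$.

If $E>d/2$, let $\mathcal W$ be the event in Lemma \ref{prune}(ii). On
$\mathcal W^\ell$ we have $g[1,\ell]\ge g^\circ_{E+\varepsilon}[1,\ell]$. By
(\ref{cramer}) with $a=b$, replacing one of the $\ell$ trees changes
$g^\circ_{E+\varepsilon}[1,\ell]$ by a factor of at most $2$. Imposing the condition
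$\mathcal W$ on one tree at a time, we get
$$\Ex[g[1,\ell];\mathcal W^\ell]\ge(1-2e^{-d/5})^\ell\,\Ex g^\circ_{E+\varepsilon}[1,\ell].$$
By Lemma \ref{prune}(i), the $\ell$th root of the right side tends to a limit which is
at least $(1-2e^{-d/5})(1+4h^2)/d>1/d$. This again contradicts Lemma \ref{res}. Hence
$B$ has measure zero.

Now suppose that some $E\in[0,d^{3/4}]$ is frozen. Lemma \ref{reg} is not available, so
we extract estimates from (\ref{theta}). If $(\log^2d)/d\le p<1$, then with probability
at least $1-e^{-dp/8}\ge1-p$ the root has at least $dp/2$ children with $\Theta\ge y_p$.
If in addition $|\Gamma_o(z)|^2>2/(dp)$, then $\Theta_o>y_p$. Letting $\eta\to0$ we
obtain
\begin{equation}\label{tail}
\Pb(|\Gamma_o|>\tau)\le\frac4{d\tau^2}\qquad\text{for }0<\tau\le\frac1{\log d}.
\end{equation}
Thus $\Pb(|\Gamma_o|\ge1)\le4(\log^2d)/d$ and $\Ex\min(|\Gamma_o|,1)\le5/\sqrt d$. Put
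$m=\lceil\log^3d\rceil$. Here $o(1)$ will refer to $d\to\infty$. By Markov's inequality,
with probability at least $0.9-o(1)$, fewer than $m$ children have $|\Gamma|\ge1$, and
the other children contribute at most $50\sqrt d$ to $|S_o|$.

With probability $1-o(1)$, every child of the root has at least $d/4$ children with
$\Theta\ge y_{1/2}$. Also $\Theta_o\le y_{1/2}$ with probability at least $1/2$. Using
(\ref{theta}) twice and letting $\eta\to0$, we find that
$\sum_w\Gamma_w^2\le(4/d)(E-S_o)^2$ with probability at least $1/2-o(1)$, where $w$
runs over the children of $o$. When this and the event of the previous paragraph both
occur, the Cauchy--Schwarz inequality gives
$$|E-S_o|\le E+50\sqrt d+2\sqrt{m/d}\;|E-S_o| .$$
Together with (\ref{tail}) for $\tau=d^{-1/4}$, this shows that the following set
$\mathcal W$ has probability at least $1/3$. It consists of the trees in which
$d^{1/4}\le|E-S_o|\le2d^{3/4}$ and fewer than $m$ children of the root have
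$|\Gamma|\ge1$. On $\mathcal W^\ell$ we have $|g[1,\ell]|\ge(3d^{3/4})^{-\ell}$, and
$1/(9d^{3/4})>m/d$. So Lemma \ref{res} gives a contradiction once we know that $\nu$
has a non-zero absolutely continuous part.

To prove this, mark each vertex independently with probability $m/d$. Let $W_v$ be the
sum of $\Gamma$ over the unmarked children of $v$. With probability $1-o(1)$ the root
has at most $2m$ marked children, all with $|\Gamma|<1$. Hence
$d^{1/4}/2\le|E-W_o|\le3d^{3/4}$ with probability at least $1/4$. By the pigeonhole
principle there is $R\ge d^{1/4}/4$ such that
$$p_0:=\Pb\big(5R/4\le|E-W_o|\le7R/4\big)\ge\frac1{8\log d}.$$
Call $v$ $0$-nice if $|\Gamma_v|<1$. Call it $(k+1)$-nice if
$5R/4\le|E-W_v|\le7R/4$ and it has at most $2m$ marked children, all with
$|\Gamma|<1$, of which at least $K$ are $k$-nice. These events decrease with $k$. The
marked and the unmarked children are independent, and $mp_0\to\infty$. So by induction
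each of the events has probability at least $p_0/2$. The same is true of their
intersection, on which we call $v$ nice.

Let $Y$ have the law of $\Gamma_o$ given that $o$ is nice. Under this conditioning, the
first $K$ nice marked children give independent copies of $Y$, independent of the
remaining children. Thus $Y$ has the law of $1/(Z-Y^{(1)}-\cdots-Y^{(K)})$, where
$R\le|Z|\le2R$, and $|Y|\le2/R$. The variable $Y$ is not constant, since it is non-zero
and the number of nice marked children can be either $K$ or $K+1$ with the other
children unchanged. An independent pair then gives condition (b) of Lemma
\ref{fourier} for some $v_0>0$. Apply that lemma with $p=0$, with all $Y_m$ distributed
as $Y$, and with $r=\lfloor\log|\xi|/(12\log R)\rfloor$. It gives
$|\Ex e^{i\xi Y}|=O(|\xi|^{-1/2})$ as $|\xi|\to\infty$. So the sum of three independent
copies of $Y$ has a density. The law of $S_o$ dominates a positive multiple of the law
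of this sum. Hence $S_o$, and with it $\Gamma_o$, has a non-zero absolutely continuous
part. This completes the proof of (i).

\medskip
It remains to prove (ii). Let $I\subset(d^{3/4},E_c-h)$ be a compact interval. For
infinite $T$ let $\mathcal N(T)$ be the set of $E\in I$ with
$\im\Gamma_o(E+i\eta)\to0$, and for finite $T$ let it be empty. By (i) this set has
Lebesgue measure zero. Suppose that $o$ is strong, and let $y$ be a robust child, so
that $T_y$ is infinite. If $\im\Gamma_o(E+i\eta)\to-\infty$, then
$E+i\eta-S_o\to0$, which forces $E\in\mathcal N(T_y)$. By Proposition \ref{facts}(i)
and Lemma \ref{avg}(i), $\mu_o$ is absolutely continuous on $I$. As before, the same
holds at every strong vertex. Now apply Lemma \ref{avg}(ii) with $\mathcal H$ equal to
the absolutely continuous subspace of the range of $P_I$. $\quad\Box$

\section{Concluding remarks}
We have shown that for large $d$ the local limit of $G(n,d/n)$ passes from extended to
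localized states at the energies $\pm(d+1+O(1/d))$. The main question left open is
whether the two windows of width $2e^{-d/300}$ shrink to points. Our argument compares
$T$ with $T^\circ$, and it cannot resolve energy differences smaller than the
probability of a high degree. As in \cite{AL}, one would need monotonicity of the exact
growth rate, including the contribution of the wild vertices.

The point spectrum in Theorem \ref{main}(iii) is not just the known set of atoms. By
Lemma \ref{avg}(i), if the root is strong then almost surely $\mu_o$ gives no mass to
the algebraic numbers above $d^{3/4}$. On the other hand, the second moment of $\mu_o$
is the degree of the root, which is unbounded. Eigenfunctions of finite support have
algebraic eigenvalues. So at arbitrarily high energies there are, with positive
probability, decaying eigenfunctions of infinite support.

The equation $d\lambda(E)=1$ says that the expected number of walks in a tree of
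bounded degree grows at rate $E$. This suggests that $E_c$ is exponentially close to
the largest eigenvalue of $G(n,d/n)$ after its vertices of degree above $2d$ are
deleted. We have not proved this. It would identify the mobility edge with the term
$np$ in the theorem of \cite{KS}, and it agrees with the correction $np+1$ that
F\"uredi and Koml\'os \cite{FK} found in denser graphs.

Finally, our constants force $d$ to be very large, and we have proved part (ii) only
above $d^{3/4}$. It would be interesting to know the position of the mobility edge for
moderate $d$, where the stars and the average degree no longer live on separate scales.

\end{document}
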